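# Primitive ideals of shifted Yangians and quantized Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the primitive ideals of the shifted Yangian $Y_\mu$ for every simple Lie algebra and every shift, including Drinfeld's Yangian $Y_0$. The nonzero ones correspond bijectively to the finite-dimensional simple modules over the algebras $Y_\nu$ with $\nu\ge\mu$, and the dimension of the module is the Goldie rank. The quantized Coulomb branches of quiver gauge theories of finite type are exactly the proper primitive quotients which are domains, and every simple module which is not faithful factors through one of them. Finally, we compute the annihilators of all simple highest weight modules, obtaining Yangian versions of theorems of Duflo and Joseph.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra, with Dynkin nodes $I$. Each coweight $\mu$ determines a shifted Yangian $Y_\mu$. Let $\mathbf p=(p_i)_{i\in I}$ be a tuple of monic polynomials such that $\lambda=\sum_i(\deg p_i)\varpi_i^\vee$ satisfies $\lambda\ge\mu$. There is then a homomorphism from $Y_\mu$ to a ring of difference operators [GKLO], [KWWY], [BFN]. Its image $Y^\lambda_\mu(\mathbf p)$ is called a truncated shifted Yangian.

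For simply-laced $\mathfrak g$, Weekes [We] proved that this image is the whole quantized Coulomb branch of the corresponding quiver gauge theory, at $\hbar=1$ and with the roots of the $p_i$ as flavour parameters. The other types are treated in [NW].

Thus Coulomb branches are quotients of shifted Yangians. We ask, conversely, which quotients a shifted Yangian has. We determine all of its primitive ideals, that is, the annihilators of all simple modules, with no finiteness condition on the modules.

Let $\nu=\mu+\sum_i\mathbf v_i\alpha_i^\vee$ with $\mathbf v\in\mathbb N^I$, and let $V$ be a finite-dimensional simple $Y_\nu$-module. In Section 2.4 we write down a homomorphism $\Phi_V$ from $Y_\mu$ to $\operatorname{End}(V)$-valued difference operators in $|\mathbf v|=\sum_i\mathbf v_i$ variables. Denote its kernel by $P_\mu(V)$.

**Theorem A.** *Let $\mu$ be any coweight.*

*(a) The map $V\mapsto P_\mu(V)$ is a bijection*
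$$\bigsqcup_{\nu\ge\mu}\{\text{finite-dimensional simple }Y_\nu\text{-modules}\}/\!\cong\ \ \longrightarrow\ \{\text{nonzero primitive ideals of }Y_\mu\}.$$

*(b) The algebra $Y_\mu/P_\mu(V)$ is Noetherian. Its ring of fractions is the algebra of matrices of size $\dim V$ over the skew field of the $|\mathbf v|$-th Weyl algebra.*

The left-hand side is explicit. It consists of the simple modules $L(\psi)$ with highest weights
$$\psi_i(u)=p_i(u)\,Q_i(u+d_i)/Q_i(u),\tag{1.1}$$
where $p_i,Q_i$ are monic polynomials and $\deg p_i=\langle\nu,\alpha_i\rangle$. This known description is recovered in Section 5.3.

Our second theorem characterizes Coulomb branches in terms of the ring $Y_\mu$ alone.

**Theorem B.** *The proper primitive quotients of $Y_\mu$ which are domains are exactly the quantized Coulomb branches $Y_\mu^\lambda(\mathbf p)$. Every simple $Y_\mu$-module is either faithful or factors through one of them.*

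The highest weights which are tuples of rational functions form a crystal, a version of Nakajima's monomial crystal. Its operators are given by a bracketing rule on zeros and poles (Section 5.3).

**Theorem C.** *(a) If $\psi$ is not rational, then $L(\psi)$ is faithful.*

*(b) Each connected component of the crystal contains a unique $\psi^+$ of the form (1.1). For every $\psi$ of degree $\mu$ in that component, $\operatorname{Ann}L(\psi)=P_\mu(L(\psi^+))$. In particular, two simple $Y_\mu$-modules with rational highest weights have the same annihilator if and only if these weights lie in the same component.*

*(c) If $\mu$ is dominant, for example if $\mu=0$, then every primitive ideal of $Y_\mu$ is the annihilator of a simple highest weight module.*

### 1.1. Our approach

The algebra $Y_\mu$ is not Noetherian, and an arbitrary simple module need not contain an eigenvector for the Cartan subalgebra. So we begin with identities instead of modules.

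In Section 3 we show that, modulo any nonzero ideal, certain products of currents are killed by a polynomial in their spectral parameters. In a primitive quotient, the density theorem converts these identities into a truncation condition on the Cartan currents. In Section 4 we use that condition to find the spectrum of the Cartan subalgebra. We then recover the formulas for $\Phi_V$ at a generic point of this spectrum. Section 5 contains the proofs of Theorems B and C.

### 1.2. Relation to other work

The closest results concern category $\mathcal O$. Hernandez and Zhang [HZ] proved that its simple objects factor through truncations. Category $\mathcal O$ for a fixed truncation is described in [KTWWY], where the monomial crystal appears. See also [VV] for non-simply-laced types in the trigonometric setting, and [KLLPW] for the Grothendieck ring and coproducts. Biswal and Sierra [BS] showed that proper quotients of enveloping algebras of loop algebras have polynomial growth. To our knowledge, the primitive ideals of $Y_\mu$ have not previously been classified for any $\mathfrak g$.

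Our statements are modelled on the theory of $U(\mathfrak{gl}_n)$. Theorem A is the analogue of the description of primitive ideals and Goldie ranks by finite W-algebras [Lo], [Pr]. Theorem B is the analogue of Mœglin's theorem [Mo], and Theorem C of the theorems of Duflo [Du] and Joseph [Jo]. In type A, finite W-algebras are themselves quotients of shifted Yangians [BK].

Among our tools, the shuffle realization goes back to Feigin, Odesskii and Enriquez [En], and $\Phi_V$ is a form of the Drinfeld coproduct, cf. [GTL]. The use of density in Section 3.4 is borrowed from the theory of generalized polynomial identities [Ma]. Section 4 uses ideas from the theory of Galois orders and Gelfand–Tsetlin modules [FO], [Web]. Section 5.2 uses a variant of Chari's braid group action [Ch].

### 1.3. Some conventions

Write $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and $\mu_i=\langle\mu,\alpha_i\rangle$. Let $d_i$ be the coprime positive integers for which $d_ic_{ij}$ is symmetric. Set
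$$b_{ij}=\tfrac12d_ic_{ij},\qquad \rho_{ij}(x)=\frac{x+b_{ij}}{x-b_{ij}},\qquad q_i=q^{d_i},\qquad C_{ij}=\frac{q_i^{c_{ij}}-q_i^{-c_{ij}}}{q_i-q_i^{-1}}.$$

Rational functions of $u$ are expanded at $\infty$. Over a commutative $\mathbb C$-algebra $R$, the monic series in $R((u^{-1}))$ form a $\mathbb Z[q^{\pm1}]$-module. We write it exponentially, with $\phi^q(u)=\phi(u+\frac12)$. An element of $\mathbb Z[q^{\pm1}]$, or a matrix over it, which is invertible at $q=1$ acts bijectively on series with leading term $1$. Indeed, its action on the coefficients of $\log\phi$ is triangular.

A **word** $\mathbf X=X_1\cdots X_n$ is a sequence of Laurent series, its letters, with coefficients in some algebra. The letter $X_a$ carries a variable $z_a$, which travels with it when letters are permuted. For a polynomial $g$ we put
$$\mathbf X[g]=\text{the coefficient of }(z_1\cdots z_n)^{-1}\text{ in }X_1(z_1)\cdots X_n(z_n)\,g.$$
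If $g$ has coefficients in the algebra, they stay on the right.

## 2. Shifted Yangians

### 2.1. Generators and relations

The algebra $Y=Y_\mu$ is generated by the coefficients of series
$$E_i(u)=\sum_{r\ge1}E_i^{(r)}u^{-r},\qquad F_i(u)=\sum_{r\ge1}F_i^{(r)}u^{-r},\qquad H_i(u)=u^{\mu_i}+\sum_{r>-\mu_i}H_i^{(r)}u^{-r}.$$
The $H_i^{(r)}$ commute, and
$$[E_i[f],F_j[g]]=\delta_{ij}H_i[fg],\tag{2.1}$$
$$H_i(u)E_j[g]=E_j[\rho_{ij}(u-z)g]\,H_i(u),\tag{2.2}$$
$$E_iE_j[(z_1-z_2-b_{ij})g]=E_jE_i[(z_1-z_2+b_{ij})g].\tag{2.3}$$
The word on the right of (2.3) is obtained by exchanging the two letters. We also impose the Serre relations, and the images of all these relations under the anti-involution which swaps $E_i,F_i$ and fixes $H_i$.

We use the PBW theorem in the following form; see [Le], [FKPRW], and [HZ], [NW] for non-simply-laced types. Let $Y^+,Y^0,Y^-$ be the subalgebras generated by the $E_i$, $H_i$, $F_i$ respectively.

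- **(P1)** Multiplication $Y^-\otimes Y^+\otimes Y^0\to Y$ is bijective. The algebra $Y^0$ is polynomial in the $H_i^{(r)}$. The algebras $Y^\pm=\bigoplus_{\beta\in\mathbb N^I}Y^\pm_\beta$ do not depend on $\mu$.
- **(P2)** The filtration on $Y^+$ with $\deg E_i^{(r)}=r-1$ has associated graded $U(\mathfrak n[t])$.
- **(P3)** For each positive root $\gamma$, choose iterated commutators $E_\gamma^{(r)}=[E^{(1)}_{i_1},[\dots,E_{i_k}^{(r)}]]$ corresponding to a nonzero root vector, and likewise $F_\gamma^{(r)}$. The ordered monomials in $E_\gamma^{(r)},H_i^{(r)},F_\gamma^{(r)}$ are a basis. The degrees $r$, $r+\mu_i$, $r+\langle\mu,\gamma\rangle$ define a filtration whose associated graded is the polynomial ring on these elements.

Reordering a monomial never increases the total height of its roots. So (P3) remains true if we add a fixed multiple of $\operatorname{ht}\gamma$ to the degrees of $E_\gamma^{(r)}$ and $F_\gamma^{(r)}$. We do this so that all degrees are positive.

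### 2.2. The Cartan subalgebra

Define $A_j(u)\in1+u^{-1}Y^0[[u^{-1}]]$ by $H_i=u^{\mu_i}\prod_jA_j^{-C_{ji}}$. By (2.2), $A_i(u)$ commutes with $E_j$ for $j\neq i$, and
$$A_i(u)E_i[g]=E_i\Big[\frac{u-z-d_i/2}{u-z+d_i/2}\,g\Big]A_i(u).\tag{2.4}$$
Taking linear combinations of the coefficients of $\log A_i(u)$, we get polynomial generators $s_{i,k}$ ($k\ge0$) of $Y^0$ with
$$[s_{i,k},E_j[g]]=\delta_{ij}E_j[z^kg],\qquad [s_{i,k},F_j[g]]=-\delta_{ij}F_j[z^kg].\tag{2.5}$$

Let $\ell$ be the dual Coxeter number times $\max_i d_i$, and put $\tau=1+q^2+\dots+q^{2\ell-2}$. The matrix $N=\tau C^{-1}$ has entries in $\mathbb Z[q^{\pm1}]$ [GTL, Appendix A]. Set
$$\Theta_j=\prod_iH_i^{-N_{ij}},\qquad\text{so that}\qquad H_i^\tau=\prod_j\Theta_j^{-C_{ji}}.\tag{2.6}$$
Up to a scalar rational function, $\Theta_j(u)$ equals $A_j(u)A_j(u+1)\cdots A_j(u+\ell-1)$. The coefficients of the $\Theta_j$ generate $Y^0$.

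Any two letters $X,X'$ among the $E_i,F_i,H_i,\Theta_i$ satisfy an **exchange relation**
$$XX'[\pi(z-z')g]=X'X[\pi'(z-z')g],\tag{2.7}$$
where $\pi,\pi'$ are monic polynomials with roots in $\mathbb Q$.

A **weight** of degree $\mu$ is a character of $Y^0$, that is, a tuple $\psi=(\psi_i)$ of monic series of degrees $\mu_i$. Weights multiply componentwise, and $\Theta_j(\psi)$ is multiplicative in $\psi$. Define
$$\mathsf M_{j,a}=\big((u-a)^{-C_{ji}}\big)_{i\in I},\qquad \mathsf R_{j,a}=\big(\rho_{ij}(u-a)\big)_{i\in I}=\mathsf M_{j,a+d_j/2}\,\mathsf M_{j,a-d_j/2}^{-1}.$$
Then $\mathsf M_{j,a}$ has degree $-\alpha_j^\vee$, and $\Theta_i(\mathsf M_{j,a})=(u-a)^{\delta_{ij}\tau}$.

For $\mathbf a=(a_{i,r})\in\mathbb C^{\mathbf v}$ put $\mathsf M_{\mathbf a}=\prod_{i,r}\mathsf M_{i,a_{i,r}}$, and write $\mathsf M_{\mathbf a,i}$ for its $i$-th component. These weights form a closed subvariety $\mathsf{Conf}_{\mathbf v}\cong\mathbb C^{\mathbf v}/\Sigma$, where $\Sigma=\prod_i\Sigma_{\mathbf v_i}$ is a product of symmetric groups. For an ideal $J\subset Y$, let $Z(J)$ be the set of weights vanishing on $J\cap Y^0$.

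### 2.3. The shuffle realization

Let $\Lambda_\beta$ be the ring of polynomials in variables $z_{i,1},\dots,z_{i,\beta_i}$ ($i\in I$) which are symmetric for each $i$. On the degree $\beta$ part of the free algebra on the $E_i^{(r)}$, define
$$\operatorname{sh}\big(E_{i_1}\cdots E_{i_n}[g]\big)=\operatorname{Sym}\Big(g\prod_{a<b}\zeta_{ab}\Big),\qquad\zeta_{ab}=\frac{z_a-z_b+b_{i_ai_b}}{z_a-z_b}.$$
Here Sym sums over all ways of renaming the $z_a$ as distinct variables $z_{i_a,r}$. Note that $\rho_{i_ai_b}(z_a-z_b)=\zeta_{ab}/\zeta_{ba}$. We include a proof of the next lemma so as to have it in all types.

**Lemma 2.1.** *An element $x$ of the free algebra vanishes in $Y^+$ if and only if $\operatorname{sh}(x)=0$. Consequently $Y^\pm_\beta$ is a finitely generated torsion-free $\Lambda_\beta$-module of rank one.*

*Proof.* We take $\mu=0$ and use induction on $\beta\ne0$. Compute $[x,F_j[f]]$ by (2.1), and move $H_j$ to the right by (2.2). The result lies in $Y^+_{\beta-\alpha_j}\otimes Y^0$. Its image under $\operatorname{sh}\otimes1$ is the coefficient of $z^{-1}$ in
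$$f(z)\operatorname{sh}(x)\prod_b\frac{z-z_b}{z-z_b-b_{j\,i_b}}\,H_j(z),$$
where $z=z_{j,\beta_j}$ and $z_b$ runs over the other variables.

If $x=0$ in $Y^+$, this coefficient vanishes for all $f$. Since the $H_j^{(r)}$ are linearly independent, $\operatorname{sh}(x)=0$. Conversely, if $\operatorname{sh}(x)=0$, then $x$ commutes with every $F_j^{(1)}$. The adjoint action of $\mathfrak g$ on $Y_0$ is locally finite, and $\beta$ is not antidominant. Hence $x=0$. ∎

### 2.4. Difference operators and the ideals $P_\mu(V)$

Let $\mathscr D=\mathscr D_{\mathbf v}$ be generated by the field $\mathbb C(\mathbf w)$, in variables $w_{i,r}$ with $1\le r\le\mathbf v_i$, and commuting invertible elements $\mathsf u_{i,r}$. The relations are $\mathsf u_{i,r}w_{j,s}=(w_{j,s}+\delta_{ij}\delta_{rs}d_i)\mathsf u_{i,r}$. Orient the Dynkin diagram, put $W_j(u)=\prod_r(u-w_{j,r})$, and set
$$\mathsf e_{i,r}=-\frac{\prod_{j\to i}W_j^{-C_{ji}}(w_{i,r}-\frac{d_i}2)}{d_i\prod_{s\ne r}(w_{i,r}-w_{i,s})}\,\mathsf u_{i,r}^{-1},\qquad\mathsf f_{i,r}=\frac{\prod_{i\to j}W_j^{-C_{ji}}(w_{i,r}+\frac{d_i}2)}{\prod_{s\ne r}(w_{i,r}-w_{i,s})}\,\mathsf u_{i,r}.$$
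For a $Y_\nu$-module $N$, where $\nu=\mu+\sum\mathbf v_i\alpha_i^\vee$, consider the formulas
$$\begin{aligned}H_i(u)&\mapsto H_i^N(u)\,\mathsf M_{\mathbf w,i}(u),\\ E_i[g]&\mapsto E_i^N[g]+\sum_r\mathsf e_{i,r}\,(gH_i^N)(w_{i,r}+\tfrac{d_i}2),\\ F_i[g]&\mapsto F_i^N[g\,\mathsf M_{\mathbf w,i}]+\sum_r\mathsf f_{i,r}\,g(w_{i,r}-\tfrac{d_i}2).\end{aligned}\tag{2.8}$$
The one-dimensional modules are the $L(\mathbf p)$, on which $E_i=F_i=0$ and $H_i=p_i$ is a polynomial. For these, (2.8) is the homomorphism of [GKLO], [BFN, Appendix B], [NW], with image $Y_\mu^\lambda(\mathbf p)$.

We now explain the meaning of (2.8) in general. Let $\Omega\subset\mathbb C$ be a finite union of cosets of $\mathbb Q$. Call $N$ **rational** (with respect to $\Omega$) if $Y^0$ acts locally finitely and, for each $m\in N$, the series $E_i(u)m$, $F_i(u)m$ and $H_i(u)^{\pm1}m$ are rational with poles in $\Omega$. In that case
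$$E_i[g]=\sum_{a\in\Omega}E_{i,a}[g],\qquad E_{i,a}[g]m=\operatorname{Res}_{u=a}g(u)E_i(u)m,$$
which makes sense for every $g$ regular on $\Omega$. The same holds for $F_i$. By (2.2), the operators $E_{i,a}$ and $F_{i,a}$ multiply generalized weights by $\mathsf R_{i,a}$ and $\mathsf R_{i,a}^{-1}$ respectively. On a given vector only finitely many jets of $g$ matter. Therefore, by the Chinese remainder theorem, each relation holds separately at each point.

The simple highest weight module $L(\psi)$ is rational whenever $\psi$ is. Indeed, by (2.1) the highest weight vector is killed by $F_i[g]$ whenever $g\psi_i$ is a polynomial, and (2.7) carries rationality to all other vectors. Every finite-dimensional simple module is of this form.

Call $\mathbf a\in\mathbb C^{\mathbf v}$ **generic** if its coordinates lie in distinct cosets of $\mathbb Q$ outside $\Omega$. Let $G_{\mathbf a}$ have basis $|\mathbf a'\rangle$, for $\mathbf a'\in\mathbf a+\prod_id_i\mathbb Z^{\mathbf v_i}$. On it $w_{i,r}$ acts by $a'_{i,r}$, and $\mathsf u_{i,r}$ lowers $a'_{i,r}$ by $d_i$.

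**Proposition 2.2.** *For rational $N$ and generic $\mathbf a$, the formulas (2.8) make $N\otimes G_{\mathbf a}$ a $Y_\mu$-module. Its submodules are the $N'\otimes G_{\mathbf a}$ for submodules $N'\subset N$.*

*Proof.* The case $N=L(1)$ makes $G_{\mathbf a}$ a module, with currents $E_i^G,F_i^G$. Relation (2.2) holds term by term.

In (2.1), the terms $E^N$ and $\mathsf f$ commute. The terms $\mathsf eH^N$ and $F^N[g\mathsf M]$ also commute, since exchanging them produces the factor $\rho_{ij}(z-z')^{-1}\rho_{ji}(z'-z)^{-1}=1$. The two remaining commutators give the residues of $fgH_i^N\mathsf M_{\mathbf w,i}$ in $\Omega$ and at the points $w_{i,r}\pm d_i/2$. These are all of its poles, so (2.1) holds.

Let $x$ be a relation of $Y^+$. Expand its image, moving all $E^N$ to the left. The terms of a given bidegree involve words in $E^N$, with variables $z_b$, and words in $E^G$, with variables $z_a$. Their sum has image
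$$\operatorname{sh}(x)\prod_{a,b}\zeta_{ba}^{-1}\prod_aH^N_{i_a}(z_a)=0$$
under $\operatorname{sh}\otimes\operatorname{sh}$. The common denominator is symmetric, and it does not vanish at the relevant points. On any given vector its inverse can therefore be replaced by a symmetric polynomial, and the sum vanishes by Lemma 2.1. The relations of $Y^-$ are checked in the same way.

The spaces $N\otimes|\mathbf a'\rangle$ have no weights in common. So a submodule is graded by $\mathbf a'$, and is stable under each term of (2.8). The functions $\mathsf M_{\mathbf a',i}$ are invertible on $\Omega$, and $H_i^N$ is invertible outside $\Omega$. Hence the submodule is stable under $Y_\nu$ and all $\mathsf u_{i,r}^{\pm1}$. ∎

The module $N\otimes G_{\mathbf a}$ is again rational, for a larger $\Omega$. The construction also works over any algebraically closed field $K\supset\mathbb C$, with $\mathbf a\in K^{\mathbf v}$.

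Now let $V$ be finite-dimensional and simple. Since the points $\mathbf a'$ are Zariski dense, (2.8) defines a homomorphism
$$\Phi_V:Y_\mu\longrightarrow\operatorname{End}(V)\otimes\mathscr D^\Sigma,$$
whose kernel $P_\mu(V)$ is the annihilator of the simple module $V\otimes G_{\mathbf a}$. So $P_\mu(V)$ is primitive. The first line of (2.8) gives
$$Z(P_\mu(V))=\bigcup_{\chi\text{ a weight of }V}\chi\,\mathsf{Conf}_{\mathbf v}.\tag{2.9}$$
In particular $P_\mu(V)\neq0$. The set $\chi\,\mathsf{Conf}_{\mathbf v}$ determines $\chi$ and $\mathbf v$, as one sees from the divisors of the $\Theta_j$ at a generic point. Hence **$V$ is determined by $Z(P_\mu(V))$**, and the map in Theorem A is injective.

## 3. Identities in proper quotients

In this section $J\subset Y$ is a nonzero two-sided ideal, $B=Y/J$, and $\Gamma\subset B$ is the image of $Y^0$. We say that $f\in Y^0[z_1,\dots,z_n]$ **kills** a word $\mathbf X$ if $\mathbf X[fg]\in J$ for all $g$. A word is **null** if it is killed by a nonzero polynomial with coefficients in $\mathbb C$. By (2.7), nullity does not depend on the order of the letters.

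### 3.1. Null words

**Lemma 3.1.** *Some word in the letters $E_i,F_i$ is killed by a nonzero $f\in Y^0[z]$.*

*Proof.* Write $Y=\bigoplus Y_{\alpha,\beta}$, where $Y_{\alpha,\beta}=Y_\alpha^-Y_\beta^+Y^0$. By Lemma 2.1, each summand is finitely generated and torsion-free of rank one over $R=\Lambda_\alpha\otimes\Lambda_\beta\otimes Y^0$. On it, $\operatorname{ad}s_{i,k}$ acts by
$$\sum_az_{i,a}^k-\sum_b(z'_{i,b})^k,$$
where $z$ and $z'$ are the variables of $\Lambda_\beta$ and $\Lambda_\alpha$.

The resulting homomorphisms $\mathbb C[\operatorname{ad}s_{i,k}]\to R$ have distinct kernels for distinct $(\alpha,\beta)$. Indeed, $k=0$ gives $\beta_i-\alpha_i$, while the Hankel matrix of these power sums has rank $\beta_i+\alpha_i$. Therefore a nonzero element of $J$ with the fewest possible components lies in a single $Y_{\alpha,\beta}$.

By [St], the power sums above generate the ring of supersymmetric polynomials. This ring contains every multiple of $\prod_{i,a,b}(z_{i,a}-z'_{i,b})$ in $\Lambda_\alpha\otimes\Lambda_\beta$. Thus $J$ contains a nonzero $R$-submodule of $Y_{\alpha,\beta}$, and so it contains $fY_{\alpha,\beta}$ for some nonzero $f\in R$. ∎

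**Lemma 3.2.** *Suppose that $f\in Y^0[z]$ kills a word $\mathbf X$ in the $E_i,F_i$. Let $S\subset I$. Suppose that the top homogeneous part of $f$, as a polynomial in the $s_{i,k}$, stays nonzero when we set $s_{i,k}=0$ for $i\notin S$. Then $\mathbf XE_{j_1}\cdots E_{j_e}$ is null for some $j_1,\dots,j_e\in S$.*

*Proof.* Let $e$ be the degree of $f$ in the $s_{i,k}$, and let $x_a$ be the variable of $E_{j_a}$. Put $\partial_a=\sum_kx_a^k\,\partial/\partial s_{j_a,k}$. By hypothesis we can choose the $j_a\in S$ so that $\partial_1\cdots\partial_ef\in\mathbb C[z,x]$ is nonzero.

For $T\subset\{1,\dots,e\}$, place the letters $E_{j_a}$ with $a\in T$ to the right of $\mathbf X$, and the others to its left. By (2.5), this word is killed by $f_T=\exp(\sum_{a\in T}\partial_a)f$. By (2.7), there is a nonzero $\pi\in\mathbb C[z,x]$ such that every $\pi f_T$ kills $\mathbf XE_{j_1}\cdots E_{j_e}$. The alternating sum of the $\pi f_T$ is $\pm\pi\,\partial_1\cdots\partial_ef$. ∎

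**Lemma 3.3.** *A null word remains null when a letter $E_i$ or $F_i$ is replaced by $H_i$.*

*Proof.* Let $0\neq f(z,\mathbf z)$ kill $E_i\mathbf X$, and let $z'$ be the variable of a new letter $F_i$. Then $f$ kills $F_iE_i\mathbf X$ and $E_i\mathbf XF_i$. By (2.7), $f\pi$ kills $E_iF_i\mathbf X$ for some nonzero $\pi(z',\mathbf z)$. By (2.1), the nonzero polynomial $f(z,\mathbf z)\pi(z,\mathbf z)$ kills $H_i\mathbf X$. The case of $F_i$ is the same. ∎

### 3.2. Hankel ideals

Let $R$ be a commutative $\mathbb C$-algebra and $\phi\in R((u^{-1}))$. Denote by $\mathfrak h_n(\phi)\subset R$ the ideal of $n\times n$ minors of the bilinear form $(f,g)\mapsto\phi[fg]$. Equivalently, it is generated by the elements $\phi\cdots\phi[\Delta g]$, where the word has $n$ letters and $\Delta$ is the Vandermonde determinant. Call $\phi$ **quasi-rational** if some $\mathfrak h_n(\phi)$ is nilpotent. In that case some word $\phi\cdots\phi$ is null.

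**Lemma 3.4.** *(a) If $\phi_1\cdots\phi_k$ is killed by a nonzero $f\in\mathbb C[z]$ of degree less than $n$ in each variable, then $\prod_a\mathfrak h_n(\phi_a)=0$.*

*(b) The monic quasi-rational series are closed under products, inverses and shifts of $u$.*

*Proof.* (a) Repeat each letter $\phi_a$ exactly $n$ times, with variables $z_{a,1},\dots,z_{a,n}$. The new word is killed by every $f(z_{1,r_1},\dots,z_{k,r_k})$. By Cramer's rule, these polynomials generate an ideal containing $\prod_a\Delta(z_{a,\bullet})$.

(b) Let a subscript $+$ denote the polynomial part of a series. Then
$$(\phi\chi)[fg]=\phi[f(\chi g)_+]+\chi[(\phi f)_+g].$$
Hence $\mathfrak h_{2n}(\phi\chi)\subset\mathfrak h_n(\phi)+\mathfrak h_n(\chi)$. If $\phi$ has leading term $1$, then $f\mapsto(\phi f)_+$ is bijective, and taking $\chi=\phi^{-1}$ gives $\mathfrak h_n(\phi^{-1})\subset\mathfrak h_n(\phi)$. Finally, $u^{\pm1}$ is quasi-rational, and shifts do not change $\mathfrak h_n$. ∎

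**Proposition 3.5.** *For each $j$, some word $\Theta_j\cdots\Theta_j$ is null.*

*Proof.* By Lemma 3.1, Lemma 3.2 with $S=I$, and Lemma 3.3, some word $H_{i_1}\cdots H_{i_k}$ is null.

Suppose that each $i_a$ is equal or adjacent to an element of a subset $S\subset I$. By Lemma 3.4(a), $J$ contains a product $h=h_1\cdots h_k$, where $h_a$ is a nonzero polynomial in the coefficients of $\log(u^{-\mu_{i_a}}H_{i_a})$. These coefficients are linear forms in the $s_{i,r}$. They remain linearly independent when we set $s_{i,r}=0$ for $i\notin S$, because $c_{i,i_a}\ne0$ for some $i\in S$. So Lemma 3.2 applies to $h$ and the empty word. Together with Lemma 3.3, it gives a null word in the letters $H_i$ with $i\in S$.

The Dynkin diagram is connected. Taking for $S$ balls of decreasing radius about a node $i$, we reach a null word $H_i\cdots H_i$. By Lemma 3.4, every $H_i$ is quasi-rational over $\Gamma$, and hence so is $\Theta_j$. ∎

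### 3.3. A finiteness lemma

The next lemma takes the place of RTT relations. It concerns $Y$ itself. Fix $j$, and write $\Theta=\Theta_j$.

**Lemma 3.6.** *There are $y_1,\dots,y_k\in Y$ such that $Y\,\Theta(u)\subset\sum_ay_a\,\Theta(u)\,Y[u]$.*

*Proof.* Let $\mathcal B_n$ be the right $Y[u]$-module generated by the series $\mathbf X[g]\Theta(u)$, for words $\mathbf X$ of length at most $n$ in the $E_i,F_i$. The union of the $\mathcal B_n$ contains $Y\Theta(u)$.

Consider a word of length $n$. Its $a$-th letter can be moved to the right of $\Theta(u)$ provided that $g$ is divisible by a certain polynomial in $z_a,\dots,z_n,u$, which is monic in $z_a$. The quotient of $\mathbb C[z,u]$ by these $n$ polynomials is finite over $\mathbb C[u]$. By induction, $\mathcal B_n$ has finitely many generators of the required form.

It remains to show that $\mathcal B_n=\mathcal B_{n-1}$ for large $n$. Modulo shorter words, the $E$'s commute with the $F$'s. So it suffices to prove that
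$$Y^+_\beta\,\Theta(u)\subset\sum_{\beta'<\beta}Y^+_{\beta'}\,\Theta(u)\,Y^+[u]\tag{3.1}$$
for all but finitely many $\beta$, together with the same statement for $Y^-$, whose proof is identical.

First take $\beta=(\ell+1)\alpha_j$, and write $E=E_j^{(1)}$. By (2.4),
$$[E,[E,A_j(u)]]=E_jE_j[1-2\phi_2+\phi_1\phi_2]\,A_j(u),\qquad \phi_a=1-\frac{d_j}{u-z_a+d_j/2}.$$
The first factor on the right has shuffle image
$$2(1-\phi_1)(1-\phi_2)-2d_j\frac{\phi_2-\phi_1}{z_1-z_2}=0.$$
By the Leibniz rule, $(\operatorname{ad}E)^{\ell+1}\Theta(u)=0$. So $E^{\ell+1}\Theta(u)$ lies in the right side of (3.1). That side is stable under all $\operatorname{ad}s_{j,k}$, and $Y^+_\beta=\Lambda_\beta E^{\ell+1}$ by Lemma 2.1. This proves (3.1) for this $\beta$. For $\beta=(\ell+1)\alpha_i$ with $i\neq j$ it is trivial.

Let $x\mapsto x_u$ be the automorphism of $Y^+[u]$ which sends $E_i[g(z)]$ to $E_i[g(z-u)]$. Let $\mathcal L_\beta$ consist of those $x\in Y_\beta^+$ for which $x_u\Theta(u)$ lies in the right side of (3.1). Then $\mathcal L=\bigoplus\mathcal L_\beta$ is a left ideal, and it contains each $Y^+_{(\ell+1)\alpha_i}$. By (2.4), it also contains $E_i[\pi g]$ for all $i$ and $g$, for some monic $\pi$.

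By (P2), $\operatorname{gr}(Y^+/\mathcal L)$ is a cyclic $\mathfrak n[t]$-module. Its generator is killed by $e_it^k$ for large $k$, and by $(e_it^k)^{\ell+1}$ for all $k$. So the action factors through a finite-dimensional nilpotent Lie algebra, generated by elements which act locally nilpotently. The span of all such elements $y$ is stable under each $\exp\operatorname{ad}y$, so it is the whole Lie algebra. Ordered monomials in a basis of such elements show that the module is finite-dimensional. Hence $\mathcal L_\beta=Y_\beta^+$ for almost all $\beta$, which proves (3.1). ∎

**Corollary 3.7.** *If $\psi$ is rational, then $\operatorname{Ann}L(\psi)\ne0$.*

*Proof.* Applying the anti-involution gives $\Theta(u)Y\subset\sum_aY[u]\,\Theta(u)y_a'$. For the highest weight vector $m$, the series $\Theta(u)y'_am$ have a common denominator $p(u)$. So the coefficients of negative powers of $u$ in $p(u)\Theta(u)$ annihilate $L(\psi)$. ∎

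### 3.4. Primitive quotients

**Theorem 3.8.** *If $J\neq0$ is primitive, there is a monic $p\in\mathbb C[u]$ such that $\mathsf P_j(u):=p(u)\Theta_j(u)$ lies in $\Gamma[u]$ for all $j$.*

*Proof.* Fix $j$. By Proposition 3.5, some nonzero $f_0\in\mathbb C[z_1,\dots,z_n]$ kills the word with $n$ letters $\Theta$.

We first show that any word $\mathbf W$ obtained from it by inserting letters $E_i,F_i$ is killed by a nonzero polynomial in $z_1,\dots,z_n$ alone. Suppose not, and let $\mathfrak a$ be the ideal of complex polynomials killing $\mathbf W$. Its zero set dominates $\mathbb C^n$. So it contains a point at which $f_0\ne0$ and $z_1,\dots,z_n$ are pairwise incongruent modulo $\mathbb Q$.

Sort the letters by the class modulo $\mathbb Q$ of their coordinate at this point. Each class contains at most one $\Theta$. We can therefore bring the $\Theta$'s together by exchanging only letters from different classes. By (2.7), $\mathfrak a$ then contains $\pi f_0$ for a polynomial $\pi$ which does not vanish at our point. This is a contradiction.

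Every element of $Y$ is a sum of terms $\mathbf X[g]h$ with $h\in Y^0$, and $h$ can be moved to the right by (2.5). So for any $y_1,\dots,y_{n-1}\in Y$ there is a nonzero $f\in\mathbb C[z]$ such that the coefficient of $(z_1\cdots z_n)^{-1}$ in
$$fg\;\Theta(z_1)\,y_1\,\Theta(z_2)\cdots y_{n-1}\,\Theta(z_n)\tag{3.2}$$
vanishes in $B$ for all $g$. By Lemma 3.6, finitely many such products generate all of them as a right $Y[z]$-module. Hence **$f$ can be chosen independently of the $y_a$**.

Let $M$ be a faithful simple $B$-module. It has countable dimension, so $\operatorname{End}_BM=\mathbb C$. By the density theorem, the $y_a$ can be made to agree with arbitrary rank one operators on given finite-dimensional subspaces. It follows that a tensor $\sum x_1\otimes\dots\otimes x_n\in B^{\otimes n}$ is zero if $\sum x_1y_1x_2\cdots y_{n-1}x_n=0$ for all $y_a$.

Apply this to (3.2). For every linear functional $\xi$ on $B$, the scalar series $\phi=\xi(\Theta(u))$ has the property that $f$ kills $\phi\cdots\phi$. By Lemma 3.4(a) with $R=\mathbb C$, the Hankel matrix of $\phi$ has rank bounded independently of $\xi$. By Kronecker's theorem, $\phi$ is rational with a denominator of bounded degree.

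These series $\phi$ form a vector space. The denominator of a generic linear combination of rational functions is the least common multiple of their denominators. So all the $\phi$ have a common denominator $p$, which we may take to be the same for all $j$. ∎

**Corollary 3.9.** *Let $J\neq0$ be primitive, and put $c_j=1-\ell-d_j/2$. Then $\mathsf P_j(z+c_j)$ kills $E_j$, and $\mathsf P_j(z+d_j/2)$ kills $F_j$. The algebra $\Gamma$ is finitely generated, and $B$ is Noetherian.*

*Proof.* By (2.4), $\mathsf P_j(u)E_j[g]=E_j[\theta(u-z)g]\mathsf P_j(u)$, where
$$\theta(x)=\Big(\frac{x-d_j/2}{x+d_j/2}\Big)^\tau$$
has a simple pole at $c_j$. Choose a polynomial $t$ such that $t(x)\theta(x)-(x-c_j)^{-1}$ is a polynomial. Replace $g$ by $t(u-z)g$ and take the coefficient of $u^{-1}$. This gives the first claim. The second follows in the same way from the pole of $\theta^{-1}$ at $d_j/2$. The coefficients of the $\mathsf P_j$ generate $\Gamma$.

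Give $B$ the filtration induced by (P3), and denote symbols by bars. The algebra $\operatorname{gr}B$ is a commutative Poisson algebra, and the image of $\operatorname{gr}Y^0$ in it is generated by the coefficients of the $\bar{\mathsf P}_j$. The first claim shows that $\bar{\mathsf P}_j(u)\bar E_j(u)$ is a polynomial.

Each $\bar E_\gamma(u)$ is obtained from some $\bar E_j(u)$ by applying derivations $\{\bar E_i^{(1)},\cdot\}$. So it becomes a polynomial after multiplication by a power of the monic polynomial $\bar{\mathsf P}_j$. The same holds for $\bar F_\gamma(u)$. The resulting recursions show that $\operatorname{gr}B$ is finitely generated. Hence $B$ is Noetherian. ∎

## 4. The classification

Let $J$ be a nonzero primitive ideal, and keep the notation $B,\Gamma,p$. Put $Z=Z(J)$, which is an affine variety, and $\Omega=p^{-1}(0)+\mathbb Q$.

### 4.1. The spectrum of the Cartan subalgebra

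**Lemma 4.1.** *Every $\psi\in Z$ is rational. If $a$ is a pole of $\psi_i$, then $\psi\mathsf R_{i,a}\in Z$ or $\psi\mathsf R_{i,a}^{-1}\in Z$.*

*Proof.* Suppose that $f,f'\in Y^0[z]$ kill $E_i$ and $F_i$ respectively. Then $f(z)f'(z')$ kills both $F_iE_i$ and $E_iF_i$, so $ff'$ kills $H_i$. Evaluating the coefficients at $\psi$, we see that $ff'\psi_i$ is a polynomial. With Corollary 3.9 this proves rationality.

For $h,h'\in J\cap Y^0$, relation (2.2) allows us to take for $f,f'$ the functions $\psi\mapsto h(\psi\mathsf R_{i,z})$ and $\psi\mapsto h'(\psi\mathsf R_{i,z}^{-1})$. Hence $h(\psi\mathsf R_{i,a})\,h'(\psi\mathsf R_{i,a}^{-1})=0$ for all $h,h'$. ∎

**Proposition 4.2.** *Every irreducible component of $Z$ has the form $\chi\,\mathsf{Conf}_{\mathbf v}$, where $\chi$ is rational with all zeros and poles in $\Omega$.*

*Proof.* Let $Z_{\mathbf v}$ be the closed set of weights $\psi$ such that $\psi\,\mathsf{Conf}_{\mathbf v}\subset Z$. Since $\mathsf{Conf}_{\mathbf v}$ is irreducible, Lemma 4.1 holds for $Z_{\mathbf v}$ as well. Also $p\,\Theta_j(\psi)$ is a polynomial for $\psi\in Z_{\mathbf v}$.

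Suppose that $\psi\in Z_{\mathbf v}$ has a zero or pole in a coset $\kappa$ of $\mathbb Q$ outside $\Omega$. We order $\kappa$ in the natural way. No $\Theta_j(\psi)$ has a pole in $\kappa$, so by (2.6) some $\Theta_j(\psi)$ has a zero there. Let $w$ be the largest zero in $\kappa$ of any of them, say of $\Theta_i(\psi)$. Put $a=w+d_i/2$.

In the product (2.6) for $\psi_i^\tau$, the factor with $j=i$ has its largest pole in $\kappa$ at $a$. The zeros in $\kappa$ of the other factors are at most $w+d_j(|c_{ji}|-1)/2$, which is less than $a$. Thus the largest zero or pole of $\psi_i^\tau$ in $\kappa$ is a pole at $a$, and the same is true of $\psi_i$.

The function $\Theta_i(\psi\mathsf R_{i,a}^{-1})$ has a pole at $w+d_i\notin\Omega$. So Lemma 4.1 gives
$$\psi\mathsf R_{i,a}=\psi'\,\mathsf M_{i,w+d_i}\in Z_{\mathbf v},\qquad\text{where }\psi'=\psi\,\mathsf M_{i,w}^{-1}.$$
For this new weight the largest zero is $w+d_i$, and we can repeat the argument. We get $\psi'\mathsf M_{i,w+kd_i}\in Z_{\mathbf v}$ for all $k\ge0$. As $Z_{\mathbf v}$ is closed, $\psi'\in Z_{\mathbf v'}$, where $\mathbf v'$ is obtained by increasing $\mathbf v_i$ by one.

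This step can occur at most $\dim Z$ times. So each point of $Z$ lies in a closed subset $\chi\,\mathsf{Conf}_{\mathbf v}\subset Z$ of the required form. There are countably many such subsets, and an irreducible complex variety is not a countable union of proper closed subsets. ∎

### 4.2. The module at a generic point

Choose a component $\chi_0\mathsf{Conf}_{\mathbf v}$ of $Z$ of maximal dimension, with prime ideal $\mathfrak p\subset\Gamma$. Let $K\supset\mathbb C$ be algebraically closed, and let $\mathbf a\in K^{\mathbf v}$ have algebraically independent coordinates. The weight $\chi_0\mathsf M_{\mathbf a}$ is a homomorphism $\Gamma\to K$ with kernel $\mathfrak p$. Put $M=B\otimes_\Gamma K$ and $m=1\otimes1$.

**Lemma 4.3.** *The $B$-module $M$ is faithful.*

*Proof.* Let $\mathcal N$ be the annihilator of $B\otimes_\Gamma\Gamma_{\mathfrak p}$. Each element of $\mathcal N$ is killed on the right by an element of $\Gamma\smallsetminus\mathfrak p$. Since $\mathcal N$ is finitely generated as a left ideal, $\mathcal Ns=0$ for some $s\ne0$. As $B$ is prime, $\mathcal N=0$.

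The ring $\Gamma_{\mathfrak p}$ is Artinian. So $B\otimes_\Gamma\Gamma_{\mathfrak p}$ is killed by a power of $\operatorname{Ann}M$, and therefore $\operatorname{Ann}M=0$. ∎

**Proposition 4.4.** *There is a finite-dimensional $Y_\nu\otimes K$-module $N$, where $\nu=\mu+\sum\mathbf v_i\alpha_i^\vee$, such that $M\cong N\otimes_KG_{\mathbf a}$.*

*Proof.* **Step 1: a grading.** Let $\mathbf a'\in\mathbf a+\prod d_i\mathbb Z^{\mathbf v_i}$. Say that a finite-dimensional $Y^0$-stable $K$-subspace $U\subset M$ has *type* $\mathbf a'$ if on $U$ we have
$$H_j(u)=\mathsf M_{\mathbf a',j}(u)H'_j(u),$$
where the $H'_j(u)^{\pm1}$ are rational with poles in $\Omega$. The line $Km$ has type $\mathbf a$.

Let $U$ have type $\mathbf a'$. By Corollary 3.9, $\sum_gE_i[g]U$ is a quotient of $U[z]/\mathsf P_i(z+c_i)U[z]$, on which $H_j(u)$ acts as $\rho_{ji}(u-z)H_j(u)|_U$. Decompose this last space according to the generalized eigenvalues $b$ of $z$. The summands with $b\in\Omega$ have images of type $\mathbf a'$.

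Outside $\Omega$, the operator $\mathsf P_i(u)|_U$ is an invertible operator times $\prod_r(u-a'_{i,r})^\tau$, which has simple zeros. So on a summand with $b\notin\Omega$, the variable $z$ acts by the scalar $b$, and $b\in a_{i,r}+\mathbb Q$ for some $r$. If the image of this summand is nonzero, then $\chi\mathsf M_{\mathbf a'}\mathsf R_{i,b}$ is a $K$-point of $Z$, where $\chi$ is an eigenvalue of $H'$. By Proposition 4.2 the divisor
$$[a'_{i,r}]+[b+d_i/2]-[b-d_i/2]$$
must then be effective. This forces $b=a'_{i,r}+d_i/2$, and the image has the type obtained by raising $a'_{i,r}$ by $d_i$.

The same reasoning applies to $F_i$. Hence $M=\bigoplus M_{\mathbf a'}$, where $M_{\mathbf a'}$ is the sum of the subspaces of type $\mathbf a'$. Let $w_{i,r}$ act on $M_{\mathbf a'}$ by $a'_{i,r}$. We have shown that
$$E_i[g]=E_i'[g]+\sum_re_{i,r}\,g(w_{i,r}+\tfrac{d_i}2),\qquad F_i[g]=F'_i[g]+\sum_rf_{i,r}\,g(w_{i,r}-\tfrac{d_i}2).$$
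Here $e_{i,r}$ raises and $f_{i,r}$ lowers $a'_{i,r}$ by $d_i$. The currents $E_i',F'_i$ preserve the grading, and on each vector they are rational with poles in $\Omega$.

**Step 2: the action of $\mathscr D$.** We now separate the defining relations by degree and by points. From (2.1) we get
$$e_{i,r}f_{i,r}=\operatorname{Res}_{u=w_{i,r}-d_i/2}H_i(u),\qquad f_{i,r}e_{i,r}=-\operatorname{Res}_{u=w_{i,r}+d_i/2}H_i(u).\tag{4.1}$$
Both residues are invertible, so $f_{i,r}$ is invertible. For $(i,r)\neq(j,s)$, the $F$-version of (2.3) gives
$$f_{i,r}f_{j,s}=f_{j,s}f_{i,r}\,\rho_{ij}\big(w_{i,r}-w_{j,s}-\tfrac{d_i-d_j}2\big)^{-1}.$$
The elements $\mathsf f_{i,r}$ satisfy the same relations. Together with the shift relations, these present $\mathscr D$ in terms of $\mathbb C(\mathbf w)$ and the $\mathsf f_{i,r}^{\pm1}$. So $\mathscr D$ acts on $M$ with $\mathsf f_{i,r}=f_{i,r}$, and $M=N\otimes_KG_{\mathbf a}$ for $N=M_{\mathbf a}$.

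**Step 3: the action of $Y_\nu$.** Put
$$H_j^N=H'_j,\qquad E_j^N=E'_j,\qquad F_j^N[g]=F'_j[g\,\mathsf M_{\mathbf w,j}^{-1}].$$
These operators commute with every $f_{i,r}$. For the first two this follows from (2.2) and (2.1). For the third, $F_j'(z)$ and $\mathsf M_{\mathbf w,j}(z)$ acquire the same factor $\rho_{ji}(z-w_{i,r}+d_i/2)^{-1}$ on passing $f_{i,r}$. So all three act on the tensor factor $N$ alone.

Comparing (4.1) with the same identity for $\mathsf e,\mathsf f$ gives $e_{i,r}=\mathsf e_{i,r}H_i^N(w_{i,r}+d_i/2)$. Thus $Y_\mu$ acts on $M$ by (2.8).

The relations of $Y_\mu$, taken at points of $\Omega$, are exactly the relations of $Y_\nu$ for $H^N,E^N,F^N$. For the relations of $Y^-$ we use that they are preserved under multiplication by symmetric functions, by Lemma 2.1. So $N$ is a rational $Y_\nu\otimes K$-module. By Proposition 2.2 it is generated by $m$.

**Step 4: finiteness.** If $\chi$ is a weight of $N$, then $\chi$ is defined over $\mathbb C$, and $\chi\mathsf M_{\mathbf a}$ is a $K$-point of $Z$. Hence $\chi\,\mathsf{Conf}_{\mathbf v}\subset Z$. By maximality of the dimension, this is a component of $Z$. So $N$ has finitely many weights, and by (2.5) only finitely many $Y^\pm_\beta$ act nontrivially on it. Each $Y_\beta^\pm$ maps any vector into a finite-dimensional space. Therefore $N=KY^-Y^+m$ is finite-dimensional. ∎

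*Proof of Theorem A(a).* The composition factors of $N$ have highest weights defined over $\mathbb C$. So they have the form $V_k\otimes K$, for finite-dimensional simple $Y_\nu$-modules $V_k$. Then $M$ has a finite filtration whose factors have annihilators $P_\mu(V_k)$. By Lemma 4.3, the product of these ideals lies in $J$, and each of them contains $J$. Since $J$ is prime, it equals one of them. Injectivity was shown in Section 2.4. ∎

### 4.3. Rings of fractions

Let $B=\Phi_V(Y_\mu)$. Let $S\subset\Gamma$ consist of the elements which vanish identically on no component of $Z$.

**Proposition 4.5.** *We have $BS^{-1}=\operatorname{End}(V)\otimes\mathscr D^\Sigma$. Every ideal $J'\supsetneq P_\mu(V)$ satisfies $\dim Z(J')<|\mathbf v|$.*

*Proof.* Let $\Gamma_V\subset\operatorname{End}V$ be the image of the Cartan subalgebra of $Y_\nu$, and let $\Bbbk=\mathbb C(\mathbf w)^\Sigma$. The Artinian ring $Q=\Gamma S^{-1}$ embeds in $\Gamma_V\otimes\Bbbk$. By (2.9), this embedding is an isomorphism modulo nilradicals.

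Over the larger ring, $\mathsf P_j=(p\,\Theta_j^V)\cdot W_j^\tau$ is a factorization into coprime monic polynomials. Existence and uniqueness in Hensel's lemma show that $W_j^\tau\in Q[u]$. Hence $\Bbbk\subset Q$, and then $Q=\Gamma_V\otimes\Bbbk$.

For $x\in B$, the space $\Gamma xQ$ has finite dimension over $\Bbbk$ on the right. An element $s\in S$ acts injectively on it from the left, so $s^{-1}x\in\Gamma xQ$. Thus $BS^{-1}$ is a ring, and $\mathcal NS^{-1}$ is an ideal in it for every ideal $\mathcal N\subset B$.

Commutators with $\sum_rw_{i,r}\in\Bbbk$ separate the two summands in each of the last two lines of (2.8). So $BS^{-1}$ contains the image of $Y_\nu$, which is $\operatorname{End}V$. It therefore equals $\operatorname{End}V\otimes\mathcal E$ for a ring $\mathcal E$ with $\Bbbk\subset\mathcal E\subset\mathscr D^\Sigma$. Varying $g$ in the second summands shows that $\mathbb C(\mathbf w)\mathcal E$ contains every $\mathsf u_{i,r}^{\pm1}$. It then contains every monomial in them, and Galois descent gives $\mathcal E=\mathscr D^\Sigma$.

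The ring $\mathscr D\rtimes\Sigma$ is the skew group ring of a group acting faithfully on a field. So it is simple, and so is its corner $\mathscr D^\Sigma$. Hence every nonzero ideal of $B$ meets $S$, which proves the last claim. ∎

*Proof of Theorem A(b).* The algebra is Noetherian by Corollary 3.9. By Proposition 4.5, its ring of fractions is $\operatorname{End}V\otimes(\operatorname{Frac}\mathscr D)^\Sigma$. Here $\operatorname{Frac}\mathscr D$ is the $|\mathbf v|$-th Weyl skew field. By [FMO], the invariants of the $n$-th Weyl skew field under the permutation action of $\Sigma_n$ are again the $n$-th Weyl skew field. We apply this at each node. ∎

## 5. Coulomb branches and highest weight modules

For rational $\psi$ of degree $\mu$, Corollary 3.7 and Theorem A give a unique $V(\psi)$ such that
$$\operatorname{Ann}L(\psi)=P_\mu(V(\psi)).$$
If $L(\psi)$ is finite-dimensional, then $V(\psi)=L(\psi)$.

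### 5.1. Adding one variable

In this subsection $G_a$ is the module with a single variable $w$, at the node $i$, and $\mu'=\mu+\alpha_i^\vee$.

**Lemma 5.1.** *(a) If $N$ is a simple rational module with annihilator $P_{\mu'}(V)$, then $N\otimes G_a$ has annihilator $P_\mu(V)$.*

*(b) If $P_{\mu'}(V)\subset P_{\mu'}(V')$, then $P_\mu(V)\subset P_\mu(V')$.*

*Proof.* (a) The annihilator is primitive by Proposition 2.2. By (2.8), its variety is the closure of the set of weights $\psi\mathsf M_{i,w}$ with $\psi\in Z(P_{\mu'}(V))$ and $w\in\mathbb C$. This is $Z(P_\mu(V))$. By Theorem A and (2.9), a primitive ideal is determined by its variety.

(b) Expanded at $w=\infty$, the formulas (2.8) are elements of $Y_{\mu'}((w^{-1}))[\mathsf u^{\pm1}]$ which do not depend on $N$. An expression in the generators kills $N\otimes G_a$ exactly when all coefficients of its expansion kill $N$. So $\operatorname{Ann}(N\otimes G_a)$ depends monotonically on $\operatorname{Ann}N$, and (b) follows from (a). ∎

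Call a zero $c$ of $\psi_i$ **admissible** if $\sum_{l=0}^k\operatorname{ord}_{c+ld_i}\psi_i\ge1$ for all $k\ge0$.

**Lemma 5.2.** *Let $\psi$ be rational of degree $\mu'$, let $c$ be an admissible zero of $\psi_i$, and put $\psi'=\psi\,\mathsf M_{i,c-d_i/2}$. Then $P_\mu(V(\psi))\subset P_\mu(V(\psi'))$.*

*Proof.* Let $x\in P_\mu(V(\psi))$, and let $h$ be its component in $Y^0$ under (P1). Let $m\in L(\psi)$ be the highest weight vector. By (2.8), the coefficient of $m\otimes|w\rangle$ in $x(m\otimes|w\rangle)$ has the form
$$h(\psi\mathsf M_{i,w})+\sum_{k\ge0}g_k(w)\prod_{l=0}^{k}\psi_i\big(w+\tfrac{d_i}2+ld_i\big),$$
with finitely many nonzero polynomials $g_k$. By Lemma 5.1(a), this rational function of $w$ vanishes identically. At $w=c-d_i/2$ all the products vanish, by admissibility. So $h(\psi')=0$.

Thus $P_\mu(V(\psi))$ maps the highest weight vector of $L(\psi')$ into a proper submodule, which must be zero. ∎

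### 5.2. Proof of Theorem B

If $\dim V=1$, then $Y_\mu/P_\mu(V)=Y^\lambda_\mu(\mathbf p)$ is a subring of the domain $\mathscr D$. If $\dim V>1$, then (2.9) is reducible, so the quotient is not a domain. This proves the first assertion.

For the second, let $V=L(\psi)$ be finite-dimensional. By Lemmas 5.1(b) and 5.2, it suffices to reach $\psi$ from a tuple of polynomials by steps as in Lemma 5.2.

Write $\psi=\pi\phi$, where all $\pi_i$ and $\phi_i^{-1}$ are polynomials. Encode a rational weight $\phi$ by its divisors $\xi_i=-\operatorname{div}\phi_i$. In this subsection, $q$ acts on divisors as translation by $\frac12$. Let $T_i$ multiply $\phi$ by $\prod_{b\in\xi_i}\mathsf M_{i,b+d_i/2}^{-1}$, with multiplicities. Then
$$(T_i\xi)_i=-q_i^2\xi_i,\qquad(T_i\xi)_j=\xi_j+m_{ij}\xi_i\quad(j\ne i),$$
where $m_{ij}=-q_iC_{ij}\in\mathbb N[q^{\pm1}]$.

If $\xi_i\ge0$, we can pass from $\pi\,T_i\phi$ back to $\pi\phi$ by admissible steps. To do so, restore the factors $\mathsf M_{i,b+d_i/2}$ in increasing order of $b$ within each coset of $d_i\mathbb Z$. At each step, all poles of the $i$-th component in that coset lie to the left of the zero $b+d_i$.

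We claim that the $T_i$ satisfy the braid relations, and that for $\xi\ge0$ and $y$ in the Weyl group,
$$(T_y\xi)_i\ge0\quad\text{whenever }s_iy>y.\tag{5.1}$$

Take two nodes $1,2$, and start from a single point at node $1$. Apply $T_1,T_2,T_1,\dots$, and let $t_k$ be the divisor at the relevant node just before the $k$-th step. Then
$$t_1=1,\qquad t_2=m_{12},\qquad t_3=m_{21}t_2-q_1^2t_1,\qquad t_4=m_{12}t_3-q_2^2t_2,$$
and so on. The results are as follows.

| Type | $m_{12}m_{21}$ | $t_1,t_2,\dots$ |
|---|---|---|
| $A_1\times A_1$ | $0$ | $1,\ 0$ |
| $A_2$ | $q_1^2$ | $1,\ m_{12},\ 0$ |
| $B_2$ | $q_1^2+q_2^2$ | $1,\ m_{12},\ q_2^2,\ 0$ |
| $G_2$ | $q_1^2+q_1q_2+q_2^2$ | $1,\ m_{12},\ q_2(q_1+q_2),\ q_1q_2m_{12},\ q_1q_2^3,\ 0$ |

The last term vanishes in each row, and $T_2$ fixes the starting point. This gives the braid relations. The terms are nonnegative, which gives (5.1) in rank two.

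In general, choose $j$ with $s_jy<y$. Write $y=y'y''$, with $y'\in\langle s_i,s_j\rangle$ and $y''$ minimal in its coset. By induction on length, $T_{y''}\xi$ is nonnegative at $i$ and $j$. The rank two case now gives (5.1).

Apply the $T_i$ along a reduced expression for the longest element $w_0$. By (5.1), every step can be undone by admissible steps. Moreover $(T_{w_0}\xi)_i=-q_i^2(T_{s_iw_0}\xi)_i\le0$ for all $i$. So $\pi\,T_{w_0}\phi$ is a tuple of polynomials, as required. ∎

### 5.3. The crystal

Let $\psi$ be rational. Fix a node $i$ and a coset of $d_i\mathbb Z$. List the zeros and poles of $\psi_i$ in this coset in increasing order, with multiplicity. Write "(" for a zero and ")" for a pole, and match brackets as usual.

If $c$ is the leftmost unmatched zero, put $\tilde f\psi=\psi\,\mathsf M_{i,c-d_i/2}$. If $b$ is the rightmost unmatched pole, put $\tilde e\psi=\psi\,\mathsf M_{i,b+d_i/2}^{-1}$. Each operator reverses the chosen bracket, so they are mutually inverse. Note that $c$ is admissible. Let $\varepsilon(\psi)$ be the number of unmatched poles, summed over all nodes and cosets.

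We have $\varepsilon(\psi)=0$ exactly when $\psi$ has the form (1.1). In that case $L(\psi)$ is finite-dimensional. For $\mathbf p=1$ this is Drinfeld's theorem [Dr]. The general case follows by replacing $H_i$ with $p_iH_i$ and $E_i[g]$ with $E_i[p_ig]$. The converse follows by applying the next lemma at each node.

**Lemma 5.3.** *For $\mathfrak g=\mathfrak{sl}_2$ and rational $\psi$, we have $\dim Z(\operatorname{Ann}L(\psi))\ge\varepsilon(\psi)$.*

*Proof.* We omit the node from the notation. Let $m\in L(\psi)$ be an eigenvector of weight $\chi$. Suppose that $\chi$ has a pole of order $k$ at $y$, and that $E_y[g]m=0$ for all $g$. We claim that $\chi\mathsf R_y^{-k}$ is a weight.

By (2.1) and (2.2), for words with $k$ letters,
$$E_y\cdots E_y[g]\;F_y\cdots F_y[f]\,m=\operatorname{Res}_{z_1=y}\cdots\operatorname{Res}_{z_k=y}\Big(\sum_{\sigma\in\Sigma_k}U_\sigma\,\sigma(g)\,f\prod_a\chi(z_a)\Big)m.$$
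Each $U_\sigma$ is a product of factors $\rho(z_a-z_b)^{\pm1}$, so it is regular with value $\pm1$ at $(y,\dots,y)$. Take $f=\prod_a(z_a-y)^{a-1}$ and $g=\prod_a(z_a-y)^{k-a}$. For $\sigma\ne1$, the product $\sigma(g)f$ is divisible by some $(z_a-y)^k$. So only $\sigma=1$ contributes, and the result is nonzero. This proves the claim.

Now let $b$ be the rightmost unmatched pole in some coset, and put $k_n=-\sum_{l=0}^n\operatorname{ord}_{b-l}\psi$. These integers are positive, and for large $n$ they equal the number of unmatched poles in the coset. The weight
$$\chi_n=\psi\prod_{l<n}\mathsf R_{b-l}^{-k_l}$$
has a pole of order $k_n$ at $b-n$. For $n\geq1$ it also has a pole of order $k_{n-1}$ at $b-n+1$.

Every weight of $L(\psi)$ is $\psi$ times a product of $\mathsf R^{-1}$'s, so $\chi_n\mathsf R_{b-n}$ is not a weight. By the claim and induction, every $\chi_n$ is a weight. Doing this in each coset in turn, we find weights with $2\varepsilon(\psi)$ poles outside any given finite set. On the other hand, a point of (2.9) has at most $2|\mathbf v|$ poles outside a fixed finite set. ∎

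**Proposition 5.4.** *Whenever $\psi'=\tilde f\psi$ is defined, $V(\psi')=V(\psi)$.*

*Proof.* Let $\mu$ be the degree of $\psi'$. By Lemma 5.1(a), the assertion is that $L(\psi')$ and $L(\psi)\otimes G_a$ have the same annihilator.

First let $\mathfrak g=\mathfrak{sl}_2$. We prove the assertion together with the equality $\dim Z(\operatorname{Ann}L(\psi))=\varepsilon(\psi)$, by induction on $\varepsilon(\psi)$. The equality holds when $\varepsilon(\psi)=0$. If it holds for $\psi$, then $Z(P_\mu(V(\psi)))$ has dimension $\varepsilon(\psi)+1=\varepsilon(\psi')$. Lemma 5.2 gives $P_\mu(V(\psi))\subset\operatorname{Ann}L(\psi')$. By Lemma 5.3 and Proposition 4.5, this inclusion is an equality.

For general $\mathfrak g$, let $i$ be the node of $\tilde f$. Let $Y_{(i)}\subset Y$ be generated by $Y^0,E_i,F_i$. It is generated by a shifted Yangian of $\mathfrak{sl}_2$, with $u$ rescaled by $d_i$, and by the coefficients of the $\Theta_j$ for $j\ne i$, which are central in it. Put $\mathfrak m^\pm=\bigoplus_{\beta\notin\mathbb N\alpha_i}Y^\pm_\beta$. Let $\operatorname{pr}:Y\to Y_{(i)}$ be the projection along $\mathfrak m^-Y+Y\mathfrak m^+$.

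Each of our two simple modules decomposes as $M=M^{\rm top}\oplus\mathfrak m^-M$, where $M^{\rm top}$ is a nonzero $Y_{(i)}$-submodule killed by $\mathfrak m^+$. By simplicity,
$$xM=0\iff\operatorname{pr}(YxY)\,M^{\rm top}=0.$$
The two top spaces are $L(\psi'_i)$ and $L(\psi_i)\otimes G_a$. On both, $\Theta_j$ acts by $\Theta_j(\psi)$ for $j\ne i$. By the rank one case they have the same annihilator in $Y_{(i)}$, which finishes the proof. ∎

*Proof of Theorem C.* Part (a) follows from Lemma 4.1.

For (b), Proposition 5.4 shows that $V(\psi)$ is constant on each connected component. Say it is a $Y_\nu$-module. Each operator $\tilde e$ raises the degree of $\psi$ by a simple coroot, and this degree is always at most $\nu$. So after finitely many steps we reach $\psi^+$ with $\varepsilon(\psi^+)=0$. Then $V(\psi)=V(\psi^+)=L(\psi^+)$, which also shows that $\psi^+$ is unique.

For (c), the zero ideal is covered by (a). Consider $P_\mu(L(\psi^+))$. Suppose that $\psi$ lies in the component of $\psi^+$ and has degree $\mu+\beta$, where $\beta\neq0$ is a sum of simple coroots. There is a node $i$ in the support of $\beta$ with $\langle\beta,\alpha_i\rangle>0$. Since $\mu$ is dominant, $\psi_i$ has positive degree, so it has an unmatched zero. Applying $\tilde f$ replaces $\beta$ by $\beta-\alpha_i^\vee$. Starting from $\psi^+$, we eventually reach a weight of degree $\mu$, and (b) applies. ∎

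**Remark 5.5.** Part (c) can fail when $\mu$ is not dominant. For $\mathfrak{sl}_2$, the primitive quotient $Y^0_{-\alpha^\vee}(1)$ is the ring of differential operators on $\mathbb C^\times$. The element $E^{(1)}$ is invertible in it, so it has no highest weight modules.
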